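# On the Calegari–Geraghty vanishing conjecture for GL_n over CM fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mod p cohomology of GL_n over a CM field F, localized at a generic maximal ideal with irreducible Asai representation, is concentrated in the Borel–Wallach range [q₀, q₀+l₀]. This holds for every n, every level and every coefficient system, under conditions on the pair (F,p) that can be arranged by a solvable extension of F. When p splits completely in F, we need no condition on the degree of F for the p-distinguished ordinary part, and for the full cohomology we obtain the range up to an error smaller than n².

## 1. Introduction

In their Hida theory for GSp₄, Tilouine and Urban needed mod p cohomology to vanish below the middle degree. They conjectured that it does so after localizing at a non-Eisenstein maximal ideal [TU1, Conjecture 1]. The general form of this prediction is the vanishing conjecture of Calegari and Geraghty [CG, Conjecture B(4)(a)].

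Let F be an imaginary CM field, with maximal totally real subfield F⁺ of degree f, and let n ≥ 2. Put

$$d=n^2f,\qquad q_0=\tfrac12 n(n-1)f,\qquad l_0=nf-1 .$$

For a neat level K = ∏K_v, the locally symmetric space X_K of GL_n/F has dimension d−1 = 2q₀+l₀.

Let E/Q_p be a sufficiently large finite extension, with ring of integers O, uniformizer ϖ and residue field k. We enlarge E freely. Let S be a finite set of rational primes containing p and the primes at which F or K ramifies. Let 𝕋^S be the spherical Hecke algebra outside S. Scholze [Sch] attaches a representation ρ_𝔪: G_F → GL_n(k) to each maximal ideal 𝔪 ⊂ 𝕋^S occurring in cohomology.

**Conjecture.** If ρ_𝔪 is absolutely irreducible, then H^i(X_K,k)_𝔪 = 0 for i ∉ [q₀, q₀+l₀].

The conjecture is a hypothesis in the integral R = T theorems of [CG], and in subsequent work on derived deformation rings such as [TU2].

### Previous results

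* With rational coefficients the statement is known, by work of Borel–Wallach and Franke [ACC, Theorem 2.4.10].
* For Shimura varieties, the torsion analogue is known under large image or genericity hypotheses. See Mokrane–Tilouine [MT], Caraiani–Scholze [CS], Koshikawa [Kos] and Yang–Zhu [YZ]. The spaces X_K are not Shimura varieties.
* For X_K, vanishing in degrees 0 and 1 settles n = 2, f ≤ 2 [TU2, §2]. Gholami's preprint [Gho] treats n = 2 at level prime to p, under further hypotheses.

To my knowledge, the conjecture was open for every n ≥ 3 over every CM field. Caraiani and Scholze write in the introduction of [CS] that they had hoped their theorem for U(n,n) would give information on it, but that so far it had not. We show that it does.

### Results

Throughout we make the following assumptions.

* **(H1)** F contains an imaginary quadratic field F₀ in which p splits, and ζ_p ∉ F. In particular p is odd.
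* **(H2)** ρ_𝔪 is *decomposed generic*. That is, there is a prime l ≠ p, totally split in F, such that for each w | l the representation ρ_𝔪 is unramified at w and no two eigenvalues of ρ_𝔪(Frob_w) have ratio l.
* **(H3)** The Asai representation of ρ_𝔪, that is, its tensor induction to G_{F⁺}, is absolutely irreducible.

Condition (H3) implies that ρ_𝔪 is absolutely irreducible. It holds whenever ρ_𝔪 ⊗ ρ_𝔪^c is absolutely irreducible.

**Theorem A.** *Let δ be the sum of the local degrees of some set of p-adic places of F⁺, and suppose n²δ ≤ q₀. For every level K and every finitely generated O-module 𝒱 with a continuous action of K_S,*

$$H^i(X_K,\mathcal V)_{\mathfrak m}=0\qquad\text{for } i\notin[\,n^2\delta,\ d-1-n^2\delta\,].$$

*In particular:*

1. *If F⁺ has a subfield of degree 2n in which p splits completely, the cohomology is concentrated in [q₀, q₀+l₀].*
2. *If p splits completely in F, the cohomology is concentrated in [q₀−r, q₀+l₀+r], where r < n² is the remainder of q₀ modulo n².*

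For (1), take the places above n−1 of the 2n p-adic places of the subfield. Every CM field not containing ζ_p has an abelian CM extension satisfying (H1) and the condition in (1). No hypothesis is made on the level, on the weight, or on ρ_𝔪 at p.

For the ordinary part the remainder disappears. Let Iw_v(b,b′), with b′ ≥ max(b,1), be the group of matrices that are upper triangular modulo p^{b′} and have diagonal entries 1 modulo p^b.

**Theorem B.** *Suppose that p splits completely in F. Let v₀ | p be a place such that the restrictions of ρ_𝔪 to the decomposition groups at v₀ and v₀^c have multiplicity-free semisimplifications. Suppose K_v = Iw_v(b,b′) at these two places, and let "ord" denote Hida's ordinary part at these two places. For every algebraic weight λ,*

$$H^i(X_K,\mathcal V_\lambda/\varpi)^{\rm ord}_{\mathfrak m}=0\qquad\text{for } i\notin[q_0,q_0+l_0].$$

Theorem B applies, for example, to GL_n over an imaginary quadratic field.

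**Corollary.**

1. *In Theorem A(1), let 𝒱 be a lattice. Then H^{q₀}(X_K,𝒱)_𝔪 is torsion-free. Exact control holds for every open normal K′ ⊂ K with K′^S = K^S:*
$$H^{q_0}(X_K,\mathcal V\otimes E/O)_{\mathfrak m}\cong H^{q_0}(X_{K'},\mathcal V\otimes E/O)_{\mathfrak m}^{K/K'} .$$
2. *In Theorem B, let Λ be the Iwasawa algebra of the pro-p part of the diagonal torus at p. If Hida's ordinary Hecke algebra localized at 𝔪 is nonzero, its dimension is at least dim Λ − l₀. This holds even if 𝔪 has no classical lift to characteristic zero.*

Part (1) follows from the Bockstein and Hochschild–Serre sequences. For (2), the ordinary complex is perfect over Λ [KT, §6], and Theorem B shows that its minimal model has length at most l₀. Now apply [CG, Lemma 6.2].

We do not prove the conjecture in all cases. Besides the restrictions on F, condition (H3) excludes the case where ρ_𝔪^c is a twist of ρ_𝔪 or of its dual.

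### Method

A class of degree greater than q₀+l₀ needs a shift of at most q₀ to reach the middle degree d of the boundary of the U(n,n) Shimura variety. There it lifts to cusp forms, as do all its twists by characters. Ribet's method then produces classes in a Selmer group for a twist W of the Asai representation. We arrange that the local conditions at p have total dimension at most q₀. The key numerical coincidence is

$$q_0=\sum_{v\mid\infty}\dim H^0(F_v^+,W).$$

It shows that this Selmer problem has non-positive Euler characteristic. We can therefore find a twist for which the Selmer group is too small, which is a contradiction.

Degree shifting comes from [ACC]. The use of parabolic ordinary parts together with deep level comes from [CN]. The treatment of ordinary cusps and of Newton polygons follows [TU1]. Section 5 adapts [Rib] and [BC1], and Section 6 is inspired by the twisting method of Mazur and Rubin [MR].

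## 2. Results that we use

We follow the conventions of [ACC, §2]. The Artin map sends uniformizers to geometric Frobenius elements, and the cyclotomic character ε has Hodge–Tate weight −1. Fix an isomorphism Q̄_p ≅ C and a complex conjugation c ∈ G_{F⁺}. Put μ = ε^{1−2n}.

Let G̃ be the quasi-split group U(n,n) over F⁺. Let P = GN be its Siegel parabolic, where G = Res_{F/F⁺}GL_n. The locally symmetric spaces X̃ of G̃ have complex dimension d.

Let Σ_p be the set of places of F above one chosen p-adic place of F₀. We identify it with the set of p-adic places of F⁺. At v ∈ Σ_p the group G̃ is GL_{2n}(F_v), and P is block upper triangular. The group G embeds by

$$(g_v,g_{v^c})\mapsto \operatorname{diag}(w_0\,{}^tg_{v^c}^{-1}w_0,\ g_v),$$

where w₀ is the antidiagonal permutation matrix.

Let 𝒮: 𝕋̃^S → 𝕋^S be the unnormalized Satake map. If a homomorphism 𝕋^S → A has the Hecke polynomials of a representation ρ, then its composite with 𝒮 has those of ρ^{c∨}μ ⊕ ρ.

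We use a single weight for G̃. At each embedding inducing a place of Σ_p, define λ̃ by

$$\tilde\lambda_i+2n-i=4^{\,2n-i}\qquad(1\le i\le 2n).$$

Let V be the corresponding algebraic representation over O. The numbers 1, 4, …, 4^{2n−1} have pairwise distinct positive differences, no two are consecutive, and their sum is odd.

Let 𝔪 be non-Eisenstein and put 𝔪̃ = 𝒮^{-1}(𝔪). All levels K̃ below satisfy K̃∩P = (K̃∩G)(K̃∩N).

**(C1)** [NT, Theorem 4.2]. The map H_c^*(X_K,k)_𝔪 → H^*(X_K,k)_𝔪 is an isomorphism.

**(C2)** [ACC, Theorem 2.4.10]. If H^*(X_K,𝒱_λ)_𝔪[1/p] ≠ 0, then GL_n/F has a cuspidal automorphic representation of weight λ.

By Kostant's theorem, the highest weights of G in H^*(Lie N, V[1/p]) correspond, at each embedding, to partitions of {1,4,…,4^{2n−1}} into sets x₁>…>x_n and y₁>…>y_n. A cuspidal weight has x_i−y_i independent of i, by Clozel's purity lemma [Clo, Lemme 4.9]. This is impossible here, as n ≥ 2. So **none of these weights is cuspidal**. This is the hypothesis of the next result.

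**(C3)** [ACC, Theorem 2.4.11 and its proof]. The space H^d(X̃,V)_𝔪̃ ⊗ C is a direct sum of spaces (π^∞)^{K̃}, with π cuspidal and cohomological for V. The decomposition respects all Hecke operators.

**(C4)** [ACC, Theorem 3.4.2]. Restriction from the Borel–Serre boundary ∂X̃ to its Siegel stratum X̃^P induces an isomorphism on H^*(−,V)_𝔪̃.

**(C5)** [CS, Theorem 1.1], [Kos, Theorem 1.3]; see also [CN, Theorem 2.1.28]. If the 2n-dimensional representation attached to 𝔪̃ is decomposed generic, then H^d(X̃,V)_𝔪̃ is torsion-free and surjects onto H^d(∂X̃,V)_𝔪̃.

**(C6)** [ACC, Theorem 2.3.3]. Each π as in (C3) has a semisimple representation r_π: G_F → GL_{2n}(Q̄_p) with the following properties.

* Above each prime other than p at which F and π are unramified, r_π is unramified and has the Hecke polynomials of π.
* At v ∈ Σ_p it is de Rham, with Hodge–Tate weights 1, 4, …, 4^{2n−1} at each embedding.
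* At each v above a prime split in F₀, including p, we have WD(r_π|_{G_{F_v}})^{F-ss} ≅ rec(π_v|det|^{(1−2n)/2}).

The representation r_π is constructed from Shin's base change of π, which is an isobaric sum of conjugate self-dual discrete representations. No two of our Hodge–Tate weights are consecutive, so these summands are cuspidal by the Mœglin–Waldspurger classification. They give a decomposition r_π = ⊕r_i with r_i^{c∨}μ ≅ r_i.

If there is only one summand, then r_π is pure [Car]. If it is also irreducible, then by [BC2, Theorem 1.2] it has a nondegenerate **symmetric** pairing with

$$\langle gx,\ cgc\,y\rangle=\mu(g)\langle x,y\rangle\qquad(g\in G_F).\tag{1}$$

**Lemma 2.1.** *Suppose the semisimplified reduction of r_π is ρ₁⊕ρ₂, where ρ₁ = ρ₂^{c∨}μ and ρ₂ are absolutely irreducible and not isomorphic. Then r_π is irreducible and has a symmetric pairing satisfying (1).*

*Proof.* Neither ρ_i is isomorphic to ρ_i^{c∨}μ. So the base change has one summand, and r_π is pure of weight 2n−1.

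If r_π is reducible, then r_π = r ⊕ r′ with r′ = r^{c∨}μ and dim r = n. Purity of det r gives

$$\mathrm{HT}_\tau(\det r)+\mathrm{HT}_{\tau c}(\det r)=n(2n-1).$$

This says that HT_τ(det r) = HT_τ(det r′), so the sum of the Hodge–Tate weights of r_π is even. That sum is odd, a contradiction. ∎

## 3. A class in the middle degree of the boundary

### 3.1 Reduction to one statement

We treat two cases together.

* In *case A*, write Σ_p = Σ₀ ⊔ Σ₁. The symbol "ord" imposes no condition.
* In *case B*, assume the hypotheses of Theorem B on p and ρ_𝔪, and write Σ_p = Σ₀ ⊔ Σ₁ ⊔ {v₀}.

Put ν = n² Σ_{v∈Σ₁}[F_v:Q_p]. In case A let κ = ν. In case B let κ be any integer with ν ≤ κ ≤ ν+n².

**Theorem 3.1.** *Let K be a principal congruence subgroup whose level is an ideal of O_{F⁺} divisible by p. If κ ≤ q₀, then H^i(X_K,k)^{ord}_𝔪 = 0 for i ≥ d−κ.*

In case B, "ord" is the part on which U = [KtK] is invertible. Here t is any element which at v₀ and v₀^c is diagonal, with entries powers of p whose exponents strictly decrease.

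This part is the same for two levels K₁, K₂ that agree elsewhere and have Iwahori factorizations at v₀, v₀^c with the same diagonal part. Indeed, for large j the operators [K₁t^jK₂] and [K₂t^jK₁] compose to U^{2j} in either order. In particular, principal level p^b and Iw(b,b) have the same ordinary cohomology.

*Deduction of Theorems A and B.* Twist Poincaré duality by the automorphism g ↦ ᵗg^{-1}, which preserves principal levels. Hecke operators given by diagonal matrices become self-adjoint. With (C1), Theorem 3.1 therefore also gives vanishing for i < κ. So at principal level the cohomology lies in [κ, d−1−κ].

For general levels and coefficients, dévissage and Nakayama's lemma reduce us to a coefficient module killed by ϖ. In Theorem B we may replace the factors of 𝒱_λ/ϖ at v₀ and v₀^c by their lowest weight quotients. This does not change the ordinary part, because the rescaled action of t kills the kernel.

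Choose a normal subgroup K′ ⊂ K that acts trivially on the coefficients and is principal, except that in case B it is Iw(b′,b′) at v₀ and v₀^c. The localized ordinary complex at level K′ is perfect over k[K/K′] and has cohomology in [κ, d−1−κ]. This ring is self-injective, so the complex is represented by projective modules in those degrees. Taking invariants gives the same range at level K.

Theorem A follows by taking ν = n²δ. For Theorem B take κ = q₀ and #Σ₁ = ⌊q₀/n²⌋, which is less than f. ∎

The rest of the paper proves Theorem 3.1. **Suppose that the top nonzero degree h of H^*(X_K,k)^{ord}_𝔪 satisfies h ≥ d−κ.** Put ℓ = max(0, d−h−ν). Then ν+ℓ ≤ κ, and ℓ = 0 in case A. Since h ≤ d−1,

$$d=h+\ell\ \text{ if }\nu=0,\qquad h+\ell+1\le d\le h+\ell+\nu\ \text{ if }\nu>0.\tag{2}$$

### 3.2 Operators at p

Let K̃ be the principal congruence subgroup of G̃ of the same level as K. Define t = (t_v)_{v∈Σ_p} by t_v = diag(p^{γ₁},…,p^{γ_{2n}}), with γ chosen as follows.

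* For v ∈ Σ₁, take γ = 0.
* For v ∈ Σ₀, take γ = (0,…,0,1,…,1), with n entries of each kind.
* For v = v₀, take γ to be a permutation of (0,…,2n−1) that decreases on each half and has exactly ℓ pairs i ≤ n < j with γ_i > γ_j. Every ℓ in [0,n²] occurs in this way.

Let L be the centralizer of t in ∏_v GL_{2n}(F_v), and let Z be the centre of L. Let U⁺ be the product of the root groups with γ_i > γ_j, and put U⁺_K = U⁺∩K̃. Let Z⁺ be the monoid of z ∈ Z with zU⁺_Kz^{-1} ⊂ U⁺_K.

Let ω be the character by which Z acts on the U⁺-coinvariants of V[1/p]. For z ∈ Z⁺, the operator ω(z)^{-1}z preserves V. With this rescaled action, the double cosets of the elements z ∈ Z⁺ define commuting Hecke operators U_z on cohomology with coefficients in V.

Put K_P = K̃∩P = K⋉N_K, and let Y be the locally symmetric space of P of level K_P. It is an open and closed part of X̃^P, and a bundle of d-dimensional tori over X_K. The operators U_z = [K_PzK_P] act on H^*(Y,V).

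Shrinking N_K away from p does not change H^*(Y,V). Hence 𝕋^S acts on it, and 𝕋̃^S acts through 𝒮 (compare [ACC, §4.2]). On Y, "ord" means the part on which U_t is invertible.

**Lemma 3.2.** *H^d(Y,V)^{ord}_𝔪 ≠ 0.*

*Proof.* Let N_p ≅ Z_p^d be the p-component of N_K. The group K_P acts trivially on V/ϖ, and K acts trivially on N_p/p. Thus K_P → N_p/p is a homomorphism. It gives classes in H¹(Y,k) that restrict to a basis of H¹ of each fibre.

By Leray–Hirsch, the Leray filtration on H^*(Y,V/ϖ) has associated graded

$$H^*(X_K,k)\otimes H^*(N_p,k)\otimes V/\varpi .$$

The Hecke correspondences are compatible with the fibration. On the associated graded, 𝕋^S acts on the first factor, and U_t acts as a tensor product of three operators.

On the first factor it is [KtK]. Away from v₀ the element t is central in G. At v₀ it gives elements of GL_n(F_{v₀}) and GL_n(F_{v₀^c}) with strictly decreasing exponents. So the invertible part of this operator is H^*(X_K,k)^{ord}.

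On the third factor it is a projector, of some rank j > 0.

For the second factor, write N_p as a product of copies of Z_p along the root groups. On a copy contracted by t, the operator is a transfer: it is 0 on H⁰ and 1 on H¹. On a copy expanded by t, it is a restriction: it is 1 on H⁰ and 0 on H¹. On a copy centralized by t, it is the identity. There are ℓ contracted copies and ν centralized copies.

Let Π(x) be the Poincaré polynomial of H^*(X_K,k)^{ord}_𝔪. The Poincaré polynomial of H^*(Y,V/ϖ)^{ord}_𝔪 is then j x^ℓ(1+x)^ν Π(x).

By Kostant's theorem and (C2), the groups H^i(Y,V)^{ord}_𝔪 are finite. Let b_i be their minimal numbers of generators. The corresponding group modulo ϖ has dimension b_i+b_{i+1}, so

$$(1+x)\sum_i b_ix^i=j\,x^{\ell+1}(1+x)^\nu\,\Pi(x).$$

If ν = 0, comparing degrees gives b_{h+ℓ} > 0. If ν > 0, dividing by 1+x gives b_i > 0 for h+ℓ+1 ≤ i ≤ h+ℓ+ν. In both cases b_d > 0 by (2). ∎

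All the U_z are invertible on the ordinary part. We can therefore fix a nonzero O-linear map

$$\lambda:H^d(Y,V)\to k$$

through which 𝕋^S acts by reduction modulo 𝔪 and U_z acts by u₀(z), for a character u₀: Z → k^×.

## 4. Twisting and lifting to cusp forms

### 4.1 A fixed twist

Write ρ₀ = ρ_𝔪. By Chebotarev we may take the prime l of (H2) outside S. Let k₀ be a finite field over which the following are defined: ρ₀, u₀, the absolutely irreducible constituents of ρ₀ at all p-adic places, and the Frobenius eigenvalues of ρ₀ above l.

Choose a prime s > max(2n, [F:Q]) not dividing #GL_n(k₀). By Grunwald's theorem there is a character χ: G_Q → k^× of order s that is unramified and nontrivial at every prime of S∪{l}. Let Σ be the set of places of F⁺ above S or above the conductor of χ. As s > [F:Q], the character χ has order s on every decomposition group of F or F⁺ above Σ or l.

Put

$$\rho_2=\rho_0\chi,\qquad \rho_1=\rho_2^{c\vee}\mu=\rho_0^{c\vee}\mu\chi^{-1}.$$

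The field k₀ contains no primitive s-th root of unity. This has two consequences.

**(a)** The representation ρ₁⊕ρ₂ is decomposed generic. Within each ρ_i this is (H2). A ratio of Frobenius eigenvalues above l, one from each ρ_i, does not lie in k₀, so it is not l.

**(b)** Let v ∈ Σ_p and α_v = χ(Art_v(p)), which has order s. An i-dimensional constituent of ρ₂|_{G_{F_v}} has determinant at Art_v(p) in α_v^i k₀^×. For ρ₁ the determinant lies in α_v^{−i}k₀^×. So ρ₁ and ρ₂ have no common constituent at v.

### 4.2 A variable twist

Let A = k[T]/(T^M) with M ≥ 1. Call a character Ψ: G_F → 1+TA *admissible* if Ψ = ∏_{q∈Q}Ψ_q, where:

* Q is a finite set of places of F, each unramified and of degree one over the rationals, and none above Σ or l;
* each Ψ_q: G_F → 1+TA is unramified outside q and trivial on the decomposition groups above Σ.

We also write Q for the set of places of F⁺ below Q. Put

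$$\rho_{2,A}=\rho_2\Psi,\qquad \rho_{1,A}=\rho_{2,A}^{c\vee}\mu .$$

View η = χΨ as a Hecke character. Let S′ consist of S and the rational primes at which η ramifies. Let det denote the determinant of the Levi factor GL_n/F of P.

Twisting the eigenvalues of 𝔪 by η∘det and composing with 𝒮 gives a homomorphism θ: 𝕋̃^{S′} → A. It has the Hecke polynomials of ρ_{1,A}⊕ρ_{2,A}. Let 𝔪̃ be the kernel of θ modulo T, and put ū(z) = u₀(z)χ(det z).

**Lemma 4.1.** *There is a level K̃′ ⊂ K̃, differing from K̃ only where η ramifies, with the following property. A submodule of H^d(X̃′,V)_𝔪̃, stable under 𝕋̃^{S′} and the U_z, has an O-linear map to A whose image contains a unit. Through this map 𝕋̃^{S′} acts by θ, and U_z acts by ū(z).*

*Proof.* *Twisting.* At each place w where η ramifies, replace K_w by the kernel of η_w∘det. This defines K′_P = K′⋉N_K. Multiplying it by sufficiently small normal subgroups of K̃ at these places gives K̃′ with K̃′∩P = K′_P.

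Let Y′ → Y be the resulting cover. Its degree on a connected component is the order of the image of a group of global units in ∏_w η_w(O_w^×). The component of Ψ_q at q kills global units, since Ψ_q is unramified elsewhere. So this degree is a power of s, and is prime to p.

The function η∘det is constant on each component C of Y′; call its value η(C). Define

$$\lambda'(x)=\sum_C\eta(C)^{-1}\,\lambda\big(\mathrm{Tr}_{Y'/Y}(x|_C)\big)\in A,\qquad x\in H^d(Y',V).$$

The image of λ′ contains a unit, because the degrees are prime to p. The Hecke operator of an element g carries classes supported where η∘det = y to classes supported where η∘det = y·η(det g)^{-1}. Hence λ′ has the eigenvalues of λ multiplied by η(det g), as required.

*Passing to the Siegel stratum.* The stratum X̃′^P is a disjoint union of pieces indexed by the adelic double cosets PgK̃′, and Y′ is the piece for g = 1. Each piece is preserved by 𝕋̃^{S′}. Let H^♭ ⊂ H^d(X̃′^P,V) consist of the classes that vanish on all pieces PuK̃′ ≠ PK̃′ with u ∈ U⁺. Restriction H^♭ → H^d(Y′,V) is surjective.

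By the Iwahori factorization of K̃ at p, an element u ∈ U⁺ lies in PK̃′ exactly when u ∈ (P∩U⁺)U⁺_K. Now

$$U_z=\sum_{x\in U_K^+/zU_K^+z^{-1}}xz ,$$

and PuxzK̃′ = P(z^{-1}uxz)K̃′. This coset equals PK̃′ only if u ∈ (P∩U⁺)U⁺_K. So H^♭ is stable under U_z.

For u = 1, the terms that contribute are exactly those with x represented in P∩U⁺_K. They define the operator U_z on Y′. Thus H^♭ → H^d(Y′,V) is equivariant.

Finally, by (a), (C4) and (C5), the module H^d(X̃′,V)_𝔪̃ surjects onto H^d(X̃′^P,V)_𝔪̃. Take the preimage of H^♭_𝔪̃. ∎

Let H be the direct summand of H^d(X̃′,V)_𝔪̃ on which each U_z has residual eigenvalue ū(z). Let 𝕋 be the image of 𝕋̃^{S′} in End(H). By Lemma 4.1, θ factors through a homomorphism

$$\theta:\mathbb T\to A .$$

By (C3) and (C5), the ring 𝕋 is local, reduced and finite flat over O. After enlarging E, it embeds in a finite product ∏_π O indexed by cuspidal representations. Each of these π has a simultaneous eigenvector for the U_z, with eigenvalues a character u_π lifting ū.

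By Lemma 2.1, each r_π is absolutely irreducible and has a symmetric pairing satisfying (1). By (C6) it is unramified outside Σ∪Q. Here we use that the rational primes below Q split in F₀.

### 4.3 The cusp forms at p

Let v ∈ Σ_p∖Σ₁. Order the blocks of L at v by decreasing γ, and let m₁, m₂, … be their sizes. Each block lies within the first n coordinates (*type 1*) or within the last n (*type 2*).

**Lemma 4.2.** *Each r_π|_{G_{F_v}} has an increasing filtration with dim gr_j = m_j. The set J_j of constituents of the reduction of gr_j is independent of π and Ψ. The sets J_j are pairwise disjoint. If block j has type i, then J_j consists of constituents of ρ_i.*

*Proof.* Put r = m₁+…+m_j. Let z(y) ∈ Z be y on the first j blocks and 1 elsewhere. Write h₁<…<h_{2n} for the Hodge–Tate weights. Then

$$\omega(z(y))=N_{F_v/\mathbf Q_p}(y)^{\,h_1+\dots+h_r-r(r-1)/2}.$$

By Casselman's theory, the normalized Jacquet module of π_v along U⁺ has a constituent with central character Δ^{1/2}ωu_π, where Δ is the modulus character. We have Δ(z(y)) = |y|^{r(2n−r)}. By (C6), the semisimplified Weil representation of r_π therefore has an r-dimensional summand whose determinant at Art_v(y) is

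$$u_\pi(z(y))\,\omega(z(y))\,|y|^{-r(r-1)/2}.\tag{3}$$

Let s₁≤…≤s_{2n} be the valuations of the eigenvalues of a lift of Art_v(p) on the Weil representation, divided by [F_v:Q_p]. Since u_π takes unit values, (3) shows that r of these slopes have sum h₁+…+h_r.

The Newton polygon lies above the Hodge polygon, so the two meet at r. It follows that s_r ≤ h_r < h_{r+1} ≤ s_{r+1}. The r smallest slopes thus define a subobject of the filtered (φ,N)-module with descent data. Its Hodge number is at least its Newton number, so it is weakly admissible.

This subobject gives a subrepresentation Fil_j with Hodge–Tate weights h₁,…,h_r. These subrepresentations are nested, and (3) gives

$$\det \mathrm{Fil}_j(\mathrm{Art}_v(y))=u_\pi(z(y))\,\varepsilon(\mathrm{Art}_v(y))^{-r(r-1)/2}.\tag{4}$$

Reduce modulo ϖ and take y = p. The determinant of gr_j lies in α_v^{−m_j}k₀^× for type 1, and in α_v^{m_j}k₀^× for type 2. By (b), all constituents of the reduction of gr_j then belong to ρ₁, respectively ρ₂.

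For v ∈ Σ₀ this determines J₁ and J₂, and they are disjoint. For v = v₀ the pieces are characters, whose reductions are determined by ū through (4). They are distinct by (b) and the hypothesis of Theorem B. ∎

## 5. The Selmer group is large

For a representation σ: G_F → GL_n(A), let W(σ) be M_n(A) with the action of G_{F⁺} given by

$$g\cdot y=\mu(g)^{-1}\sigma(g)\,y\;{}^t\sigma(cgc)\quad(g\in G_F),\qquad c\cdot y=-{}^ty .$$

Put W = W(ρ₁) and W_A = W(ρ_{1,A}). As a G_F-module, W = Hom(ρ₂,ρ₁). We also have

$$W=W_0\otimes\chi^{-2},\qquad W_A=W\otimes_k A\big((\Psi\circ\mathrm{Ver})^{-1}\big),$$

where W₀ = W(ρ₀^{c∨}μ) and Ver is the transfer. By (H3), W is absolutely irreducible.

Any complex conjugation has the form gc with cgc = g^{-1} and μ(g) = 1. In the coordinate y·ᵗρ₁(g) it acts as minus the transpose. Hence

$$\sum_{v\mid\infty}\dim H^0(F^+_v,W)=f\cdot\tfrac12n(n-1)=q_0.\tag{5}$$

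For v ∈ Σ_p∖Σ₁, let Fil_jρ_i be the largest G_{F_v}-subrepresentation of ρ_i with all constituents in J₁∪…∪J_j. Let W_v⁺ ⊂ Hom(ρ₂,ρ₁) be the space of filtration-preserving maps. For v ∈ Σ₁ put W_v⁺ = W. These subspaces do not depend on Ψ.

The Galois action on W₀ ⊕ k(1) has order prime to s. So for v ∈ Σ, no constituent of W|_{G_{F⁺_v}} is trivial or cyclotomic. Local duality and the local Euler characteristic formula give two facts:

* if v ∈ Σ and v ∤ p, then H¹(F⁺_v,W) = 0;
* if v | p, then 𝓛_v := H¹(F⁺_v,W_v⁺) is a subspace of H¹(F⁺_v,W) of dimension [F_v:Q_p]·dim W_v⁺.

At v | p we have H¹(F⁺_v,W_A) = H¹(F⁺_v,W)⊗A. Define

$$\mathrm{Sel}_\Psi=\{x\in H^1(G_{F^+,\Sigma\cup Q},W_A):\ x_v\in\mathcal L_v\otimes A\text{ for all }v\mid p\}.$$

**Proposition 5.1.** *We have Σ_{v|p} dim 𝓛_v = ν+ℓ. For every admissible Ψ with values in A = k[T]/(T^M), the module Sel_Ψ has length at least M.*

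*Proof.* **The algebra R.** Let R be the image of 𝕋[G_F] in ∏_π End(r_π). It is finite over O. By Chebotarev the trace maps R to 𝕋, and θ∘tr is the trace of ρ_{1,A}⊕ρ_{2,A}.

The map A[G_F] → M_n(A)×M_n(A) given by these two representations is surjective, by Burnside's theorem and Nakayama's lemma. The trace form on the target is perfect. Hence an element of 𝕋[G_F] that vanishes in R also vanishes in M_n(A)×M_n(A). So ρ_{1,A} and ρ_{2,A} are R-modules.

The simple R-modules are the constituents of the reductions of the r_π. Thus R/rad R = End(ρ₁)×End(ρ₂).

Taking adjoints for the pairings (1) gives a 𝕋-linear anti-involution of R, with g\* = μ(g)(cgc)^{-1}. It swaps the two factors of R/rad R. Choose x ∈ R lifting (1,−1), and replace it by (x−x\*)/2. The commutative algebra O[x] is then stable under the involution. Its unique idempotent e lifting (1,0) satisfies e\* = 1−e.

Lift matrix units of End(ρ₁) to matrix units e_{ij} ∈ eRe, and put e′_{ij} = (e_{ji})\*. The idempotents e₁₁ and e′₁₁ have rank one in each r_π. Since traces lie in 𝕋, we have e₁₁Re₁₁ = 𝕋e₁₁, and likewise for e′₁₁.

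Put B = e₁₁Re′₁₁. This finite 𝕋-module has two properties.

* It is faithful. Indeed, each r_π is absolutely irreducible, so B has nonzero image in each End(r_π).
* The involution acts trivially on it. In End(r_π), an element of B is a multiple of ⟨·,w⟩w, where w spans the image of e₁₁. This operator is self-adjoint because the pairing is symmetric.

Faithfulness gives Fitt_𝕋(B) = 0, and hence Fitt_A(B⊗_𝕋A) = 0. The Fitting ideal of an A-module of length j is (T^j). Therefore

$$\operatorname{length}\operatorname{Hom}_{\mathbb T}(B,A)=\operatorname{length}(B\otimes_{\mathbb T}A)\ge M.\tag{6}$$

It remains to embed Hom_𝕋(B,A) in Sel_Ψ.

**Cocycles.** Let σ₁ and σ₂ be ρ_{1,A} and ρ_{2,A}, written in bases adapted to our matrix units. For g ∈ R put b(g) = (e_{1i} g e′_{j1})_{i,j} ∈ M_n(B). Each φ ∈ Hom_𝕋(B,A) defines an R-module 𝓔_φ = A^{2n} by

$$g\mapsto\begin{pmatrix}\sigma_1(g)&\varphi(b(g))\\0&\sigma_2(g)\end{pmatrix}.$$

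Let z_φ(g) = φ(b(g))σ₂(g)^{-1} be the associated cocycle on G_F.

We have σ₁(g\*) = ᵗσ₂(g) and b(g\*) = ᵗb(g). Applying 𝓔_φ to the identity g\*·cgc = μ(g) gives

$$\sigma_1(cgc)=\mu(g)\,{}^t\sigma_2(g)^{-1},\qquad z_\varphi(cgc)=-{}^tz_\varphi(g).$$

So z_φ extends, with z_φ(c) = 0, to a cocycle of G_{F⁺,Σ∪Q} with values in W(σ₁) ≅ W_A.

If z_φ is a coboundary, there is a matrix y with φ(b(g)) = σ₁(g)y − yσ₂(g) for all g ∈ G_F. By linearity this holds for all g ∈ R. Taking g ∈ B gives φ = 0. Thus φ ↦ [z_φ] is injective.

**Local conditions.** Let v ∈ Σ_p∖Σ₁, and let R_v ⊂ R be the image of 𝕋[G_{F_v}]. Choose orthogonal idempotents ι_j ∈ R_v with sum 1, such that ι_j acts as 1 on the simple modules in J_j and as 0 on the others.

By Lemma 4.2, Fil_j r_π = (ι₁+…+ι_j)r_π for every π. Hence ι_iR_vι_j = 0 for i > j. It follows that ι₁+…+ι_j cuts out a G_{F_v}-stable submodule of every R-module. On ρ_{i,A} this submodule is Fil_jρ_i⊗A, because Ψ is trivial at v and v^c.

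The sum of the ι_j of type 1 is a projector of 𝓔_φ onto its submodule ρ_{1,A}. It gives an A-linear splitting of 𝓔_φ compatible with the filtrations. The cocycle defined by this splitting takes values in W_v⁺⊗A on G_{F_v}. So [z_φ] lies in Sel_Ψ, and (6) gives the length bound.

Finally, gr_j(ρ₁⊕ρ₂) has dimension m_j and belongs to ρ₁ or ρ₂ according to the type of block j. Hence

$$\dim W_v^+=\#\{(i,j):\ i\le n<j,\ \gamma_i>\gamma_j\}.$$

This is 0 for v ∈ Σ₀ and ℓ for v = v₀. The places of Σ₁ contribute ν to the sum of the dim 𝓛_v. ∎

## 6. A twist for which the Selmer group is small

**Proposition 6.1.** *Suppose Σ_{v|p} dim 𝓛_v ≤ q₀. There is a constant C such that for every M ≥ 2, after enlarging k, there is an admissible Ψ with values in k[T]/(T^M) and length Sel_Ψ ≤ C.*

*Proof.* Choose m with p^m ≥ M. Write W\* = Hom(W,k(1)).

**Step 1: characters ramified at one place.** Let Q be a finite set of auxiliary places already chosen, possibly empty. Put

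$$\mathcal U=\{x\in F^\times:\ p^m\mid \operatorname{ord}_w(x)\text{ for all }w\text{ not above }\Sigma\cup Q\}.$$

This group is finite modulo p^m-th powers. Let F′ be the compositum of F(ζ_{p^m}, 𝒰^{1/p^m}) with the fields cut out by W₀ and χ. It is finite and Galois over F⁺.

Let q be a new place of F that splits completely in F′. There is a homomorphism a_q: G_F → Z/p^m which is surjective on inertia at q, unramified elsewhere, and trivial on all decomposition groups above Σ∪Q. Indeed, by class field theory, a surjection O_q^× → Z/p^m extends to such a character if every element of 𝒰 is a p^m-th power in F_q. This holds by the choice of q.

Put ā_q = a_q∘Ver mod p. This homomorphism G_{F⁺} → F_p is ramified exactly at the place below q, and is locally trivial at Σ∪Q.

The part of F′ that does not involve χ has degree prime to s over F⁺. So Gal(F′/F⁺) has a central element g₀ of order s, which acts on W by a scalar ζ of order s and on W\* by ζ^{-1}. In particular,

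$$H^1(F'/F^+,W)=H^1(F'/F^+,W^*)=0.\tag{7}$$

**Step 2: a first-order Selmer group.** Suppose Q ≠ ∅ has been built by repeating Step 1. Let a = Σ_{q∈Q} t_qā_q with all t_q ∈ k^×.

At q ∈ Q the local Galois group acts trivially on W and on ζ_p. So H¹(F⁺_q,W) = H¹(F⁺_q,k)⊗W. The space H¹(F⁺_q,k) is a plane on which the cup product is nondegenerate and alternating. The kernel of cup product with a on H¹(F⁺_q,W) is therefore a|_q⊗W.

Let Sel(Q,a) ⊂ H¹(G_{F⁺,Σ∪Q},W) be defined by the conditions 𝓛_v at v | p and a|_q⊗W at q ∈ Q. Let Sel\*(Q,a) be the dual Selmer group for W\*. The condition at q has the same dimension as H⁰(F⁺_q,W). The Greenberg–Wiles formula and (5) give

$$\dim\mathrm{Sel}(Q,a)-\dim\mathrm{Sel}^*(Q,a)=\sum_{v\mid p}\dim\mathcal L_v-q_0\le0.\tag{8}$$

We show in Steps 3 and 4 that if Sel(Q,a) ≠ 0, then adding one place lowers its dimension.

**Step 3: choosing the place.** By (8) we can pick nonzero classes x ∈ Sel(Q,a) and y ∈ Sel\*(Q,a). By (7) they restrict to nonzero equivariant homomorphisms on G_{F′}.

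The homomorphism a is also nonzero on G_{F′}. To see this, let F″ ⊂ F′ be the subfield obtained by omitting the roots of 𝒰. By Kummer theory, G_F acts on the p-group Gal(F′/F″) through the cyclotomic character, which is nontrivial modulo p by (H1). As a is invariant under conjugation, if it vanished on G_{F′} it would vanish on G_{F″}. But a is ramified at Q, and F″ is not.

We claim that some σ ∈ G_{F′} satisfies

$$a(\sigma)\ne0,\qquad\langle x(\sigma),y(\sigma)\rangle\ne0.\tag{9}$$

Suppose first that ⟨x(σ),y(σ)⟩ = 0 for all σ ∈ G_{F′}. Then for all σ and τ,

$$\langle x(\sigma),y(\tau)\rangle+\langle x(\tau),y(\sigma)\rangle=0 .$$

Conjugating σ by a lift of g₀ multiplies the two terms by ζ and ζ^{-1}. Since ζ² ≠ 1, both terms vanish. This is impossible, because x(G_{F′}) spans the irreducible module W and y(G_{F′}) ≠ 0.

Next, averaging over the powers of g₀ shows that the image of (x,y,a) on G_{F′} is the product of the images of (x,y) and of a. So the two conditions in (9) can be met together.

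By Chebotarev, choose a new place q of degree one, unramified over the rationals and not above l, which splits in F′ and whose Frobenius σ satisfies (9).

**Step 4: the dimension drops.** Let D be the group obtained from Sel(Q,a) by dropping the unramified condition at q. The classes a|_q and ā_q|_q form a basis of H¹(F⁺_q,k), since the first is unramified and nonzero and the second is ramified. For z ∈ D write

$$z|_q=a|_q\otimes\alpha(z)+\bar a_q|_q\otimes\beta(z),$$

with linear maps α, β: D → W.

Since ā_q is locally trivial at Q, replacing a by a+tā_q does not change the earlier local conditions. Thus

$$\mathrm{Sel}(Q,a)=\ker\beta,\qquad \mathrm{Sel}(Q\cup\{q\},\,a+t\bar a_q)=\ker(\beta-t\alpha).$$

Global reciprocity applied to z∪y gives ⟨β(z),y(σ)⟩ = 0 for all z ∈ D. On the other hand, α(x) = x(σ)/a(σ) pairs nontrivially with y(σ). Hence α(x) ∉ β(D).

Let z₁,…,z_j be a basis of a complement to ker β. The vectors (β−tα)(z_i), together with α(x), are independent at t = 0. They remain independent for all but finitely many t. Since (β−tα)(x) = −tα(x), a suitable nonzero t, in a finite extension of k, gives rank(β−tα) > rank β. So the dimension drops.

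**Step 5: conclusion.** Let C₀ = dim H¹(G_{F⁺,Σ},W). Allowing ramification at one auxiliary place raises this dimension by at most n². Start with any one place as in Step 1, of degree one, unramified over the rationals and not above l. Then apply Steps 3 and 4 repeatedly. We reach Sel(Q,a) = 0 with #Q ≤ C₀+n²+1. This bound is independent of m.

Put

$$\Psi=\prod_{q\in Q}(1+t_qT)^{a_q}.$$

This is well defined because p^m ≥ M, and it is admissible. Also Ψ∘Ver ≡ 1+aT modulo T².

Since H⁰(F⁺,W) = 0, the T^j-torsion of H¹(G_{F⁺,Σ∪Q},W_A) is H¹(G_{F⁺,Σ∪Q},W_A/T^j). This identification respects the conditions at p.

Suppose T does not kill Sel_Ψ. Then some class with coefficients in W_A/T² satisfies the conditions at p and has a nonzero reduction x modulo T. The obstruction to lifting x to W_A/T² is ±a∪x, so a∪x = 0. Restricting to the places of Q shows that x ∈ Sel(Q,a) = 0, a contradiction.

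So T kills Sel_Ψ, which therefore embeds in H¹(G_{F⁺,Σ∪Q},W). We may take C = C₀+n²(C₀+n²+1). ∎

**Proof of Theorem 3.1.** We assumed h ≥ d−κ and constructed W and the local conditions 𝓛_v, independently of Ψ. Their total dimension is ν+ℓ ≤ κ ≤ q₀, so Proposition 6.1 applies. Take M > C and the character Ψ it provides. Proposition 5.1 gives

$$M\le\operatorname{length}\mathrm{Sel}_\Psi\le C,$$

a contradiction. This proves Theorem 3.1, and with it Theorems A and B. ∎

## References

[ACC] P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor, J. Thorne, *Potential automorphy over CM fields*, Ann. of Math. 197 (2023).

[BC1] J. Bellaïche, G. Chenevier, *Families of Galois representations and Selmer groups*, Astérisque 324 (2009).

[BC2] J. Bellaïche, G. Chenevier, *The sign of Galois representations attached to automorphic forms for unitary groups*, Compos. Math. 147 (2011).

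[Car] A. Caraiani, *Local-global compatibility and the action of monodromy on nearby cycles*, Duke Math. J. 161 (2012).

[CG] F. Calegari, D. Geraghty, *Modularity lifting beyond the Taylor–Wiles method*, Invent. Math. 211 (2018).

[Clo] L. Clozel, *Motifs et formes automorphes: applications du principe de fonctorialité*, in Automorphic forms, Shimura varieties, and L-functions I, Academic Press (1990).

[CN] A. Caraiani, J. Newton, *On the modularity of elliptic curves over imaginary quadratic fields*, arXiv:2301.10509.

[CS] A. Caraiani, P. Scholze, *On the generic part of the cohomology of non-compact unitary Shimura varieties*, Ann. of Math. 199 (2024).

[Gho] S. Gholami, *Non-Eisenstein cohomology of locally symmetric spaces for GL₂ over a CM field*, arXiv:2203.13747.

[Kos] T. Koshikawa, *On the generic part of the cohomology of local and global Shimura varieties*, arXiv:2106.10602.

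[KT] C. Khare, J. Thorne, *Potential automorphy and the Leopoldt conjecture*, Amer. J. Math. 139 (2017).

[MR] B. Mazur, K. Rubin, *Ranks of twists of elliptic curves and Hilbert's tenth problem*, Invent. Math. 181 (2010).

[MT] A. Mokrane, J. Tilouine, *Cohomology of Siegel varieties with p-adic integral coefficients and applications*, Astérisque 280 (2002).

[NT] J. Newton, J. Thorne, *Torsion Galois representations over CM fields and Hecke algebras in the derived category*, Forum Math. Sigma 4 (2016).

[Rib] K. Ribet, *A modular construction of unramified p-extensions of Q(μ_p)*, Invent. Math. 34 (1976).

[Sch] P. Scholze, *On torsion in the cohomology of locally symmetric varieties*, Ann. of Math. 182 (2015).

[TU1] J. Tilouine, E. Urban, *Several variable p-adic families of Siegel–Hilbert cusp eigensystems and their Galois representations*, Ann. Sci. Éc. Norm. Supér. 32 (1999).

[TU2] J. Tilouine, E. Urban, *On the cohomology of GL(N) and adjoint Selmer groups*, arXiv:2101.07740.

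[YZ] X. Yang, X. Zhu, *On the generic part of the cohomology of Shimura varieties of abelian type*, preprint (2025).
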